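\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On the self-similar blow-up rate and concentration of large solutions for the intercritical inhomogeneous NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

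\begin{document}
\maketitle

\begin{abstract}\noindent
We study the focusing inhomogeneous nonlinear Schr\"odinger (INLS) equation
$$i\partial_tu+\Delta u+|x|^{-b}|u|^{2\sigma}u=0$$
in $\R^N$, $N\geq3$. The critical index $s_c=\frac N2-\frac{2-b}{2\sigma}$ is any fixed number in $(0,1)$, and $b$ is close to $2$. We treat all $H^1$ data whose scale invariant size is less than $\exp(c_0\sigma^{-1/3})$ times that of the ground state, with no assumption of symmetry, decay or closeness to a special profile. In this class, every finite time blow-up solution has exactly the self-similar rate $\|\nabla u(t)\|_{L^2}\sim(T^*-t)^{-(1-s_c)/2}$, blow-up is stable under perturbation of the data, and every global solution is bounded in $H^1$. Blow-up solutions remain bounded in $\dot B^{s_c}_{2,\infty}$ and concentrate the critical Lebesgue norm at the origin. The proof reduces the problem to a point interaction with a logarithmic nonlinearity, for which we prove a Liouville theorem by complex analysis in the time variable.
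\end{abstract}

\section{Introduction}

This paper is concerned with the initial value problem (IVP) for the focusing inhomogeneous nonlinear Schr\"odinger (INLS) equation
\begin{equation}\label{IVP}
\begin{cases}
i\partial_tu+\Delta u+|x|^{-b}|u|^{2\sigma}u=0,\quad x\in\R^N,\ t>0,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
with $N\geq3$, $\sigma>0$ and $0<b<2$. The choice $b=0$ gives the classical NLS equation, for which we refer to Sulem and Sulem \cite{SS}.

For $\sigma<\frac{2-b}{N-2}$, Genoud and Stuart \cite{GS} proved local well-posedness in $H^1(\R^N)$. Thus each $u_0\in H^1$ gives a unique maximal solution $u\in C([0,T^*);H^1)$, which depends continuously on $u_0$ on compact subintervals, and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T^*$ if $T^*<\infty$. The flow preserves the $L^2$ norm and the energy
$$
E[u]=\frac12\|\nabla u\|_{L^2}^2-\frac{P[u]}{2\sigma+2},\qquad P[u]=\int|x|^{-b}|u|^{2\sigma+2}\,dx .
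$$
The equation is invariant under the scaling
\begin{equation}\label{scaling}
u(x,t)\mapsto\lambda^{\frac{2-b}{2\sigma}}u(\lambda x,\lambda^2t),\qquad\lambda>0,
\end{equation}
which preserves the norms of $\dot H^{s_c}$ and $L^{\sigma_c}$, where
$$
s_c=\frac N2-\frac{2-b}{2\sigma},\qquad\sigma_c=\frac{2N\sigma}{2-b}.
$$
We work in the intercritical case $0<s_c<1$. Let $Q\in H^1$ be the ground state, that is, the positive radial decreasing solution of $\Delta Q-Q+|x|^{-b}Q^{2\sigma+1}=0$. We measure all quantities relative to $Q$:
$$
\cM[u]=\frac{\|u\|_{L^2}^2}{\|Q\|_{L^2}^2},\qquad
\cG[u]=\frac{\|\nabla u\|_{L^2}^2}{\|\nabla Q\|_{L^2}^2},\qquad
\cE[u]=\frac{E[u]}{E[Q]},\qquad
\cS[u]=\cM[u]^{1-s_c}\cG[u]^{s_c}.
$$
The size $\cS$ is scale invariant. Below the mass-energy of $Q$, Farah \cite{Farah} showed that $\cS[u_0]<1$ gives a global bounded solution, while $\cS[u_0]>1$ and finite variance give blow-up in finite time. Bai and Li \cite{BL} removed the variance assumption when $\sigma<\frac2N$.

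These virial arguments do not say how a solution blows up. Scaling and the local theory lead to the lower bound
\begin{equation}\label{lower}
\|\nabla u(t)\|_{L^2}\geq\frac{c}{(T^*-t)^{\frac{1-s_c}2}},
\end{equation}
see Aloui and Tayachi \cite{AT} for a range of parameters. A solution that also obeys the reverse inequality is said to blow up at the self-similar rate, or to be of type I. Numerical and formal studies have long suggested that this is the stable form of blow-up for every $0<s_c<1$ (see \cite{SS}).

For $b=0$, Merle, Rapha\"el and Szeftel \cite{MRS10} constructed an open set of type I solutions close to the ground state when $s_c$ is small and $N\leq5$. For small $s_c$, self-similar profiles were obtained by Bahri, Martel and Rapha\"el \cite{BMR}, and their stability was studied by Li \cite{Li}. Donninger and Sch\"orkhuber \cite{DS} gave a computer assisted construction of a profile for the 3D cubic equation. For general data the known upper bounds are averaged in time and do not reach the self-similar exponent. They are due to Merle, Rapha\"el and Szeftel \cite{MRS14} for the radial NLS equation and to Cardoso and Farah \cite{CF1,CF2} for \eqref{IVP}. For instance, when $b<\min\{\frac N2,2\}$ and $\sigma<\frac2N$, \cite{CF2} gives
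$$
\int_t^{T^*}(T^*-t')\|\nabla u(t')\|_{L^2}^2\,dt'\leq C(T^*-t)^{\frac{2(2-N\sigma)}{2-N\sigma+b}} .
$$
The exponent on the right is less than $1$, whereas the self-similar rate corresponds to $1+s_c$. A related question is whether a global solution with large data can be unbounded in $H^1$.

We answer both questions on a large set of data, for every $N\geq3$ and every $s_c\in(0,1)$, provided that $b$ is close to $2$. Since
\begin{equation}\label{bsigma}
b=2-\sigma(N-2s_c),
\end{equation}
this means that $\sigma$ is small. The main result is the following a priori estimate, where $\cE_+=\max\{\cE,0\}$.

\begin{thm}\label{main}
Let $N\geq3$ and $0<s_c<1$. There exist $\sigma_0,c_0,C_0>0$, depending only on $N$ and $s_c$, with the following property. Let $0<\sigma\leq\sigma_0$, let $b$ be given by \eqref{bsigma}, and let $u_0$ belong to
$$
\cB=\left\{u_0\in H^1(\R^N);\ \cS[u_0]<\exp\big(c_0\sigma^{-1/3}\big)\right\}.
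$$
Then the solution of \eqref{IVP} satisfies
\begin{equation}\label{universal}
\cG[u(t)]\leq C_0\left(\cE_+[u_0]+\frac1{t^{1-s_c}}+\frac1{(T^*-t)^{1-s_c}}\right),\qquad0<t<T^*,
\end{equation}
where the last term is absent if $T^*=\infty$.
\end{thm}

The ground state has size $1$, and the radius of $\cB$ grows faster than any power of $(2-b)^{-1}$. For small $\sigma$ the set $\cB$ therefore extends far beyond the ground state threshold. It contains data of negative energy, such as $2Q$. Estimate \eqref{universal} has the form of the universal bounds of Pol\'a\v cik, Quittner and Souplet \cite{PQS} for the semilinear heat equation, whose type I theory goes back to Giga and Kohn \cite{GK}. We know of no earlier estimate of this kind for a focusing Schr\"odinger equation. It has the following consequences.

\begin{thm}\label{dichotomy}
Under the assumptions of Theorem \ref{main}, the following statements hold.
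\begin{itemize}
\item[(i)] If $T^*<\infty$, then $u$ blows up at the self-similar rate:
$$
0<\liminf_{t\to T^*}\,(T^*-t)^{1-s_c}\cG[u(t)]\leq\limsup_{t\to T^*}\,(T^*-t)^{1-s_c}\cG[u(t)]\leq C_0 .
$$
\item[(ii)] If $T^*=\infty$, then $u$ is bounded in $H^1$ and $\limsup_{t\to\infty}\cG[u(t)]\leq C_0\,\cE_+[u_0]$.
\item[(iii)] The map $T^*:\cB\to(0,\infty]$ is continuous. In particular, the data in $\cB$ that lead to (i) form an open subset of $H^1$. This subset contains every nonzero $u_0\in\cB$ with $E[u_0]\leq0$.
\end{itemize}
\end{thm}

We turn to the critical norm. Cardoso, Farah and Guzm\'an \cite{CFG} proved the sharp inequality
\begin{equation}\label{GNcrit}
P[f]\leq\frac{\sigma+1}{\|V\|_{L^{\sigma_c}}^{2\sigma}}\|\nabla f\|_{L^2}^2\|f\|_{L^{\sigma_c}}^{2\sigma},\qquad f\in\dot H^1\cap L^{\sigma_c},
\end{equation}
where $V$ solves $\Delta V+|x|^{-b}|V|^{2\sigma}V=|V|^{\sigma_c-2}V$ and has the least $L^{\sigma_c}$ norm among nonzero solutions. They deduced that a blow-up solution concentrates its $L^{\sigma_c}$ norm at the origin, provided that it stays bounded in $\dot H^{s_c}$. Following Merle and Rapha\"el \cite{MR}, it was later shown in \cite{CF2} that, for $b<\min\{\frac N2,2\}$ and $\sigma<\frac2N$, the critical norm grows at least like a power of $|\log(T^*-t)|$. Our last result shows that in $\cB$ the hypothesis of \cite{CFG} fails by at most a logarithm, and that the conclusion holds without it.

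\begin{thm}\label{critical}
Under the assumptions of Theorem \ref{main}, suppose that $T^*<\infty$.
\begin{itemize}
\item[(i)] The solution is bounded in $\dot B^{s_c}_{2,\infty}$ on $[0,T^*)$, and it converges in $H^s$ as $t\to T^*$ for every $0\leq s<s_c$. For $t$ close to $T^*$ and some $C=C(u)$,
$$
\|u(t)\|_{\dot H^{s_c}}^2+\|u(t)\|_{L^{\sigma_c}}^{\sigma_c}\leq C\,|\log(T^*-t)| .
$$
\item[(ii)] If $R(t)/\sqrt{T^*-t}\to\infty$ as $t\to T^*$, then
$$
\liminf_{t\to T^*}\int_{|x|\leq R(t)}|u(x,t)|^{\sigma_c}\,dx\geq\|V\|_{L^{\sigma_c}}^{\sigma_c}.
$$
\end{itemize}
\end{thm}

\begin{rem}
We determine the blow-up rate, but we do not prove convergence to a self-similar profile. The constants $\sigma_0,c_0,C_0$ come from a compactness argument, and the method gives nothing for $b$ far from $2$. Some restriction on the data is to be expected: for $b=0$, the ring solutions of \cite{MRS14} blow up faster than the self-similar rate.
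\end{rem}

Let us describe the proof of Theorem \ref{main}. As $\sigma\to0$, the potential $|x|^{-b}Q^{2\sigma}$ approaches the critical Hardy potential. In the variable $y=\log|x|$, most of the kinetic energy of $Q$ lies in a layer of length comparable to $\sigma^{-1/3}$. An energy bound forces a solution to be close to a multiple $q(t)Q$ in this layer, and outside the layer the flow becomes linear. The limit is a planar point interaction with a logarithmic nonlinearity. In the absence of radiation it reduces to the scalar equation
\begin{equation}\label{formal}
\log(-i\partial_t)\,q=\frac1{1-s_c}\,q\log|q|^2 .
\end{equation}
If \eqref{universal} fails, rescaling produces a nonzero solution of the limit problem on the whole time axis, with nonpositive energy. Such a solution does not radiate, and so both sides of \eqref{formal} are holomorphic in the upper half-plane. A pole of their quotient by $q$ would give $q$ an essential singularity in the lower half-plane, which is incompatible with \eqref{formal}. It follows that $|q|$ is constant, and the energy inequality then gives $q=0$.

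Several ideas come from earlier work. The rescaling argument is modelled on \cite{PQS}. The reduction to a Liouville theorem at nonpositive energy and the use of a Morrey norm follow \cite{MR}. The idea of restricting the time spectrum of limit trajectories through the absence of radiation is due to Komech and Komech \cite{KK}, for the Klein--Gordon equation. Linear point interactions are treated in \cite{AGHH}, and planar ones with a power nonlinearity in \cite{CCT}. A one dimensional point nonlinearity was derived from an inhomogeneous equation in \cite{CFNT}.

Section \ref{sec2} fixes the notation and contains two elementary estimates. Section \ref{sec3} describes the ground state for small $\sigma$ and bounds the energy from below. The Liouville theorem is proved in Section \ref{sec4}, and Theorem \ref{main} in Section \ref{sec5}. Theorems \ref{dichotomy} and \ref{critical} are deduced in Section \ref{sec6}.

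\section{Notation and Preliminaries}\label{sec2}

The numbers $N$ and $s_c$ are fixed, $\sigma$ is small and $b$ is given by \eqref{bsigma}. We set
$$
\beta=1-s_c,\qquad\nu=\frac{N-2}2,\qquad h=\nu^2,\qquad\eps=\sigma^{1/3},\qquad\jy=1+|y|,
$$
so that $2-b=2\sigma(\nu+\beta)$. Until the end of Section \ref{sec5}, the positive constants $c$ and $C$ do not depend on $\sigma$. The Pohozaev identities read
\begin{equation}\label{poh}
\|\nabla Q\|_{L^2}^2=\frac{1+\sigma s_c}{\sigma\beta}\|Q\|_{L^2}^2,\qquad
P[Q]=\frac{1+\sigma}{\sigma\beta}\|Q\|_{L^2}^2,\qquad
E[Q]=\frac{s_c}{2\beta}\|Q\|_{L^2}^2 .
\end{equation}

We use the cylinder $\mathcal C=\R\times\mathbb S^{N-1}$, where the sphere has total measure $1$. To $u\in H^1(\R^N)$ we associate $W\in H^1(\mathcal C)$ by
$$
u(e^y\omega)=\|Q\|_{L^2}\,|\mathbb S^{N-1}|^{-1/2}e^{-\nu y}\,W(y,\omega).
$$
The spherical mean of $W$ is $W^0(y)$, and $W^\perp=W-W^0$. We write $\|W(y)\|$ for the norm in $L^2(\mathbb S^{N-1})$. Let $w(y)$ be the function associated to $Q$, and put
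$$
p=\frac{w'}w,\qquad a(y)=e^{(2-b)y}Q(e^y\omega)^{2\sigma}=A\,e^{2\sigma\beta y}w(y)^{2\sigma},
$$
which defines the constant $A>0$. Since $Q$ is decreasing, $p\leq\nu$. Moreover,
\begin{equation}\label{ode}
w''=(h-a+e^{2y})w,\qquad a'=2\sigma(\beta+p)a,\qquad\int e^{2y}w^2\,dy=1 .
\end{equation}
In these variables the equation in \eqref{IVP} is
\begin{equation}\label{cyl}
ie^{2y}\partial_tW+\Delta_{\mathcal C}W-hW+Ae^{2\sigma\beta y}|W|^{2\sigma}W=0,
\end{equation}
and \eqref{poh} gives
\begin{align}
\cG[u]&=\frac{\sigma\beta}{1+\sigma s_c}\int_{\mathcal C}\left(|\nabla W|^2+h|W|^2\right),\label{Gcyl}\\
\frac{s_c}\beta\,\cE[u]&=\mathbf E[W]:=\int_{\mathcal C}\Big(|\nabla W|^2+h|W|^2-\frac A{1+\sigma}e^{2\sigma\beta y}|W|^{2\sigma+2}\Big).\label{Ecyl}
\end{align}
Also by \eqref{poh}, the measure
$$
d\mu=\frac{\sigma\beta}{1+\sigma}\,aw^2\,dy\,d\omega
$$
is a probability measure on $\mathcal C$.

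\begin{lemma}\label{slab}
Let $\Sigma=[j,j+1]\times\mathbb S^{N-1}$, with $j\in\R$, and let $U\in H^1(\Sigma)$. If $m=\int_\Sigma|U|^2$ and $d=\int_\Sigma|\nabla U|^2$, then
$$
\int_\Sigma|U|^{2\sigma+2}\leq m^\sigma\big(m+C\sigma(m+d)\big).
$$
\end{lemma}

\begin{proof}
By the H\"older and Sobolev inequalities, the left side is at most $m^{1+\sigma}\big(C(1+d/m)\big)^{N\sigma/2}$. Now use $C^{N\sigma/2}\leq1+C'\sigma$ and $(1+x)^{N\sigma/2}\leq1+N\sigma x/2$.
\end{proof}

The next lemma shows that an estimate of the form \eqref{universal} controls a critical Morrey norm. The loss of a power of $\sigma$ will be harmless.

\begin{lemma}\label{morrey}
Let $m\geq1$, and let $u\in C([0,T];H^1)$ be a solution with
$$
\cG[u(t)]\leq m\left(\cE_+[u_0]+t^{-\beta}+(T-t)^{-\beta}\right),\qquad0<t<T .
$$
Then, with $B^2=C\sigma^{-1/\beta}\big(m+\cS[u_0]^{1/\beta}\big)$, we have for all $t\in[0,T]$
\begin{equation}\label{mor}
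\int_{|x|\leq R}|u(x,t)|^2\,dx\leq B^2R^{2s_c}\|Q\|_{L^2}^2\qquad\text{for all }R>0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $v=u/\|Q\|_{L^2}$. By \eqref{poh}, $\|\nabla v\|_{L^2}^2\leq C\sigma^{-1}\cG[u]$ and $\cE_+[u_0]\leq C\sigma^{-1}\cG[u_0]$. If $\cE_+[u_0]R^{2\beta}\geq1$, then conservation of mass gives
$$
R^{-2s_c}\|v(t)\|_{L^2}^2\leq\cE_+[u_0]^{s_c/\beta}\cM[u_0]\leq C\sigma^{-s_c/\beta}\cS[u_0]^{1/\beta}.
$$

Now let $\cE_+[u_0]R^{2\beta}<1$. Take $\chi\in C_c^\infty$ equal to $1$ on the unit ball, and let $\chi_R=\chi(\cdot/R)$. Local conservation of mass gives $\big|\frac d{dt}\|\chi_Rv\|_{L^2}^2\big|\leq CR^{-1}\|\chi_Rv\|_{L^2}\|\nabla v\|_{L^2}$. On a time interval of length at most $2R^2$, the quantity $\|\chi_Rv\|_{L^2}$ therefore varies by at most
$$
C(m/\sigma)^{1/2}R^{-1}R^{2-\beta}=C(m/\sigma)^{1/2}R^{s_c}.
$$
By Hardy's inequality, $\|\chi_Rv\|_{L^2}\leq CR\|\nabla v\|_{L^2}$. If $t>2R^2$, we start from the time $t-R^2$, where this is at most $C(m/\sigma)^{1/2}R^{s_c}$. If $t\leq2R^2$, we start from time $0$, where $\|\chi_Rv\|_{L^2}^2\leq C\|v\|_{L^2}^{2\beta}(R\|\nabla v\|_{L^2})^{2s_c}\leq C\sigma^{-s_c}\cS[u_0]R^{2s_c}$.
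\end{proof}

Finally, we recall some classical facts (see \cite{Duren,Katz}). We write $\hat f(\tau)=\int e^{-it\tau}f(t)\,dt$. For $f\in L^\infty(\R)$, the spectrum $\spec f$ is the support of $\hat f$. The open upper and lower half-planes are $\C_\pm$.
\begin{itemize}
\item[(H1)] A bounded function with spectrum in $\{0\}$ is constant.
\item[(H2)] A bounded continuous $f$ has $\spec f\subset[0,\infty)$ if and only if it extends to a function in $H^\infty(\C_+)$, continuous up to $\R$. The extension $f(\cdot+i\eta)$ is the Poisson integral, with multiplier $e^{-\eta|\tau|}$.
\item[(H3)] If such an $f$ has no real zeros, then $\log|f|\in L^1(\frac{dt}{1+t^2})$ and $f(z)=e^{i\alpha z}\mathsf B(z)\mathsf O(z)$, with $\alpha\geq0$, $\mathsf B$ a Blaschke product and $\mathsf O$ an outer function.
\item[(H4)] (Smirnov's theorem.) If the quotient of a function in $H^\infty(\C_+)$ by an outer function has boundary values in $L^1(\frac{dt}{1+t^2})$, then it is their Poisson integral. If these values are real, it is therefore constant.
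\end{itemize}

\section{The ground state and energy estimates}\label{sec3}

\subsection{The ground state for small $\sigma$}

Let $K_0$ be the modified Bessel function, and set
$$
\phi(y)=\sqrt2\,K_0(e^y).
$$
This function is positive, $\phi'<0$, $\phi''=e^{2y}\phi$ and $\int e^{2y}\phi^2=1$. As $y\to-\infty$, it equals $-\sqrt2\,y$ plus a constant, up to an error which is exponentially small together with its derivative.

\begin{lemma}\label{GS}
For small $\sigma$ the following statements hold.
\begin{itemize}
\item[(i)] We have $a\leq h+C\eps^2$ on $\R$, $A\leq h+C\eps^2$, and $|p|\leq C$ on $(-\infty,0]$. Moreover, $w\to\phi$ in $C^1_{loc}(\R)$ as $\sigma\to0$.
\item[(ii)] There is a smallest $y_1$ with $a(y_1)=h$, and $0<p\leq\nu$ on $(-\infty,y_1]$.
\item[(iii)] We have $c/\eps\leq-y_1\leq C/\eps$, and $c\jy\leq w(y)\leq C\jy$ on $[y_1,0]$.
\end{itemize}
\end{lemma}

\begin{proof}
We use an elementary Harnack inequality. If $v>0$ and $|v''|\leq\kappa^2v$ on $[y-l,y+l]$, then comparison with the solutions of $v''=\kappa^2v$ gives
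\begin{equation}\label{harnack}
|v'(y)|\leq(\kappa+l^{-1})\,v(y).
\end{equation}

\textbf{Step 1.} Since $w\in H^1(\R)$ and $Q$ decays exponentially, $a\to0$ at $\pm\infty$. Let $y_*$ be a maximum point of $a$. At a maximum point of $w$ we have $a>h$, so $a(y_*)>h$. By \eqref{ode}, $p(y_*)=-\beta$ and $p'(y_*)\leq0$. As $p'=h-a+e^{2y}-p^2$, this gives
\begin{equation}\label{ystar}
e^{2y_*}\leq a(y_*)-h+\beta^2 .
\end{equation}
On the interval $[y_*-2/\eps,y_*-1/\eps]$ we have $a\geq e^{-C\eps^2}a(y_*)$, because $p\leq\nu$. Since $w$ has no zeros, Sturm's theorem gives a point of this interval at which $a-h-e^{2y}\leq\pi^2\eps^2$. Thus
$$
e^{-C\eps^2}a(y_*)\leq h+\pi^2\eps^2+e^{-2/\eps}\big(a(y_*)+1\big).
$$
Hence $a\leq h+C\eps^2$, and $y_*<0$ by \eqref{ystar}. By \eqref{harnack}, on each fixed half-line $(-\infty,y']$ we have $|p|\leq C$, and so $|a'|\leq C\sigma$.

\textbf{Step 2.} The point $y_1$ exists because $a(y_*)>h$. On $(-\infty,y_1]$ the function $w$ is positive and convex, and it tends to $0$ at $-\infty$. So it is increasing there, which proves (ii).

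Let $y_2\in(y_1,y_*)$ be the first point at which $p=-\beta/2$. On $[y_1,y_2]$ we have $a'\geq\sigma\beta a$. Hence $a(y_2)\geq h$ and, by Step 1, $y_2-y_1\leq C/\eps$. It also follows that $a(y_2+\cdot)\to h$ locally uniformly. If $y_2\to-\infty$ along a sequence, then $w(y_2+y)/w(y_2)\to1-\beta y/2$ by \eqref{ode}, which contradicts $w>0$. Therefore $y_2$ and $y_*$ are bounded, $-y_1\leq C/\eps$, and $a\to h$ locally uniformly.

The inequality $a\leq a(y_*)$ now gives $w(y)\leq Cw(0)e^{-\beta y}$. For $y\geq1$ we have $w''\geq4w$, and so $w(y)\leq Cw(0)e^{-2y}$. Consequently $w/w(0)$ converges in $C^1_{loc}$ to $\phi/\phi(0)$, the decaying solution of $v''=e^{2y}v$ with $v(0)=1$. Dominated convergence in the last identity of \eqref{ode} gives $w(0)\to\phi(0)$. Since $A=a(0)w(0)^{-2\sigma}$, this proves (i).

\textbf{Step 3.} On $[y_1-1/\eps,0]$ we have $|a-h|\leq C\eps^2$, since $|a'|\leq C\sigma$. Integrating \eqref{ode} from $0$, we find there
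$$
\frac{w(y)}{\jy}\leq C+\int_y^0\langle t\rangle(e^{2t}+C\eps^2)\frac{w(t)}{\langle t\rangle}\,dt .
$$
Gronwall's lemma gives $w\leq C\jy$. Then $w'(y)\leq w'(0)+C\eps^2\jy^2$, which is at most $-c$ as long as $|y|\leq\delta_1/\eps$, for some small $\delta_1>0$. As $w'(y_1)>0$, we get $-y_1>\delta_1/\eps$, and $w\geq c\jy$ on $[-\delta_1/\eps,0]$. On $[y_1,-\delta_1/\eps]$, inequality \eqref{harnack} with $\kappa=C\eps$ and $l=\delta_1/(2\eps)$ gives $|p|\leq C\eps$. Hence $w\geq c/\eps$ there, and (iii) follows.
\end{proof}

\subsection{A lower bound for the energy}\label{sec32}

In this subsection $\sigma\to0$ along a sequence, and $B=B_\sigma\geq1$ satisfies $\eps\log B\to0$. We consider functions $W\in H^1(\mathcal C)$ such that
\begin{equation}\label{class}
\sigma\|W\|_{H^1(\mathcal C)}^2\leq C,\qquad\int_{y<y'}e^{2y}|W|^2\leq B^2e^{2s_cy'}\quad\text{for all }y'\in\R .
\end{equation}
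The second condition is \eqref{mor}. Fix $Y\leq0$. The constants $c$ and $C$ do not depend on $Y$, but $\sigma$ is taken small depending on $Y$. In particular, $y_1<Y$ and $p(Y)<0$. The symbol $o(1)$ denotes a quantity that tends to $0$ for fixed $Y$, uniformly in $W$. Define
$$
Z=\frac Ww,\qquad q=Z^0(y_1),\qquad X=W-qw,\qquad D_-=\int_{y<Y}w^2|\nabla Z|^2,\qquad D_+=\int_{y>Y}|\nabla W|^2 .
$$
We split $D_+=D_+^0+D_+^\perp$ according to $W=W^0+W^\perp$. From \eqref{class} and Lemma \ref{GS},
\begin{equation}\label{easy}
D_-\leq\frac C\sigma,\qquad\int|Z|^2\,d\mu\leq C,\qquad\mu(\{y>Y\})\leq C\sigma e^{-2Y}=o(1).
\end{equation}
For $U\in H^1(\mathcal C)$ and $y'\leq0$, an integration by parts gives the ground state representation
\begin{equation}\label{GSR}
\int_{y<y'}w^2|\nabla(U/w)|^2=\int_{y<y'}\left(|\nabla U|^2+(h-a+e^{2y})|U|^2\right)-p(y')\|U(y')\|^2 .
\end{equation}

The first lemma says that $W$ is close to $qw$ in the region that carries $\mu$.

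\begin{lemma}\label{inner}
We have $|X^0(y)|^2\leq C\jy D_-$ for $y\leq Y$, and
\begin{gather}
\int_{y<y_1}(h-a)|X|^2\leq D_-,\qquad\|X\|_{H^1(y<Y)}^2\leq C\eps^{-2}D_-,\label{hardy}\\
\int_{y<Y}|Z-q|^2\,d\mu\leq C\eps D_-,\qquad|q|^2\leq C(1+\eps D_-).\label{poinc}
\end{gather}
\end{lemma}

\begin{proof}
The components $X^0$ and $X^\perp$ contribute separately to the quadratic quantities. The first nonzero eigenvalue of the sphere is $N-1\geq2$, so $\int_{y<Y}|X^\perp|^2\leq D_-$. By \eqref{GSR} with $y'=Y$, the contribution of $X^\perp$ to $D_-$ is at least
$$
\int_{y<Y}(N-1+h-a)|X^\perp|^2\geq\int_{y<y_1}(h-a)|X^\perp|^2 .
$$
Since $X^0(y_1)=0$, identity \eqref{GSR} with $y'=y_1$ shows that the contribution of $X^0$ is at least
\begin{equation}\label{radpart}
\int_{-\infty}^{y_1}\left(|\partial_yX^0|^2+(h-a)|X^0|^2\right)dy .
\end{equation}
This proves the first inequality in \eqref{hardy}, and the pointwise bound for $y\leq y_1$. For $y_1\leq y\leq Y$, Lemma \ref{GS}(iii) gives
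$$
|X^0(y)|^2\leq w(y)^2D_-\int_{y_1}^yw^{-2}\leq C\jy D_- .
$$
Hence $\int_{y_1-1/\eps}^Y|X^0|^2\leq C\eps^{-2}D_-$. For $y\leq y_1-1/\eps$ we have $a\leq he^{2\sigma\beta(y-y_1)}\leq h-c\eps^2$, because $p>0$ on $(-\infty,y_1]$. So \eqref{radpart} controls the rest of the integral. As $|\nabla X|\leq w|\nabla Z|+C|X|$, we obtain \eqref{hardy}. The first inequality in \eqref{poinc} follows since $\sigma\eps^{-2}=\eps$. The second then follows from \eqref{easy}.
\end{proof}

Let $\theta_0=\nu/(\nu+\beta)<1$, and fix $\delta\in(0,\frac12)$ such that $\theta=(1-\delta)^{-2}\theta_0<1$. Put
$$
\Psi(r)=r^2\Big(\frac{r^{2\sigma}}{1+\sigma}-1\Big),\qquad M=\frac{1+|q|}\delta,\qquad I=\int_{\{y<Y,\ |Z|\leq M\}}aw^2\,\Psi(|Z|).
$$
Since $M\leq C/\sigma$, we have $\Psi(r)\leq C\sigma r^2\log M$ for $r\leq M$. Thus \eqref{easy} gives
\begin{equation}\label{Ibound}
I\leq C(1+|q|).
\end{equation}
The kinetic and potential energies may both be of size $\sigma^{-1}$. The following proposition extracts the part of order one from their difference.

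\begin{prop}\label{energy}
There is $Y_0<0$ such that, for every $Y\leq Y_0$,
\begin{equation}\label{elow}
\begin{split}
\mathbf E[W]\geq{}&c\,(D_-+D_+^\perp)+D_+^0+p(Y)|W^0(Y)|^2-I\\
&-Ce^Y|q|^2-o(1)\left(1+D_+^0+|W^0(Y)|^2\right),
\end{split}
\end{equation}
and
\begin{equation}\label{outL2}
\eps^2\int_{y>Y}|W|^2\leq o(1)\left(1+D_++|W^0(Y)|^2\right).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{Ecyl} and \eqref{GSR},
\begin{equation}\label{split}
\mathbf E[W]=D_-+D_++p(Y)\|W(Y)\|^2-I-J_1-J_2-J_3,
\end{equation}
where
\begin{gather*}
J_1=\int_{y<Y}e^{2y}|W|^2,\qquad
J_2=\int_{y>Y}\Big(\frac{A}{1+\sigma}e^{2\sigma\beta y}|W|^{2\sigma+2}-h|W|^2\Big),\\
J_3=\int_{\{y<Y,\ |Z|>M\}}aw^2\,\Psi(|Z|).
\end{gather*}
The spectral gap of the sphere gives $\|W^\perp(Y)\|^2\leq D_+^\perp$. Lemma \ref{GS} gives $w\leq C\jy$ on $(-\infty,0]$. With the pointwise bound on $X^0$ and $\int_{y<Y}|X^\perp|^2\leq D_-$, this yields $J_1\leq Ce^Y(|q|^2+D_-)$.

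\textbf{Step 1: the outer region.} For $y\geq Y$ we have $\|W(y)\|^2\leq2\|W(Y)\|^2+2(y-Y)D_+$. On the other hand, by \eqref{class},
\begin{equation}\label{mj}
\int_{j<y<j+1}|W|^2\leq CB^2e^{-2\beta j}.
\end{equation}
Use the first bound for $y\leq\beta^{-1}\log B$ and the second for larger $y$. We get
$$
\int_{y>Y}|W|^2\leq C\,(1+|Y|+\log B)^2\left(\|W(Y)\|^2+D_+\right)+C .
$$
Since $\eps\log B\to0$, this proves \eqref{outL2}. Next we apply Lemma \ref{slab} on consecutive unit slabs. By \eqref{mj} and $A(CB^2)^\sigma\leq h+C\eps^2$,
$$
J_2\leq C\eps^2\int_{y>Y}|W|^2+C\sigma D_+\leq o(1)\left(1+D_++|W^0(Y)|^2\right).
$$

\textbf{Step 2: large values in the inner region.} Let $\xi=Z-q=X/w$. Where $|Z|>M$ we have $1<|Z|\leq(1-\delta)^{-1}|\xi|\leq2|\xi|$, and so
$$
\Psi(|Z|)\leq(1-\delta)^{-2}|\xi|^2\left(|2\xi|^{2\sigma}-1\right).
$$
For every $\xi\in\C$ we have $|\xi|^2(|2\xi|^{2\sigma}-1)\geq-C\sigma|\xi|$. Therefore
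$$
(1-\delta)^2J_3\leq\int_{y<Y}\left(4^\sigma Ae^{2\sigma\beta y}|X|^{2\sigma+2}-a|X|^2\right)+C\int_{y<Y}|\xi|\,d\mu .
$$
The last term is at most $C(\eps D_-)^{1/2}$. By \eqref{hardy} and \eqref{easy}, $\|X\|_{L^2(y<Y)}^{2\sigma}\leq1+C\sigma|\log\sigma|$. Lemma \ref{slab} thus bounds the first integral by
$$
\int_{y<Y}\left(Ae^{2\sigma\beta y}-a\right)|X|^2+C\sigma|\log\sigma|\,\|X\|_{H^1(y<Y)}^2 .
$$
Here the second term is $o(1)D_-$, by \eqref{hardy}.

On $[y_1,Y]$ we have $Ae^{2\sigma\beta y}=aw^{-2\sigma}\leq a+C\sigma$, and the resulting contribution is again $o(1)D_-$. For $y<y_1$, put $x=2\sigma(y_1-y)$. As $w(y_1)\geq1$ and $p\leq\nu$, we have $Ae^{2\sigma\beta y}\leq he^{-\beta x}$ and $a\geq he^{-(\nu+\beta)x}$. By concavity,
$$
h-a\leq h\big(1-e^{-(\nu+\beta)x}\big)\leq\frac{\nu+\beta}\beta\,h\big(1-e^{-\beta x}\big)\leq\frac{\nu+\beta}\beta\big(h-Ae^{2\sigma\beta y}\big).
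$$
This says that $Ae^{2\sigma\beta y}-a\leq\theta_0(h-a)$. The first inequality in \eqref{hardy} now gives
$$
J_3\leq\theta D_-+o(1)(1+D_-).
$$

To conclude, choose $Y_0$ so that $Ce^Y\leq(1-\theta)/2$ and $|\phi'(Y)/\phi(Y)|\leq\frac13$ for all $Y\leq Y_0$, and insert the three bounds in \eqref{split}.
\end{proof}

\section{The limit equation and a Liouville theorem}\label{sec4}

\subsection{The point interaction}

Write $(\psi,\varphi)=\int_\R e^{2y}\psi\overline\varphi\,dy$, and let $\mathcal L$ be the corresponding $L^2$ space. Let $\cH$ be the Hilbert space of functions $\psi\in H^1_{loc}(\R)$ for which
$$
\|\psi\|_\cH^2=|\mathsf q(\psi)|^2+\int_{-\infty}^0\phi^2|(\psi/\phi)'|^2+\int_0^\infty|\psi'|^2<\infty,\qquad\mathsf q(\psi)=\lim_{y\to-\infty}\frac{\psi(y)}{\phi(y)} .
$$
The limit exists whenever the first integral is finite, because $\int_{-\infty}^0\phi^{-2}<\infty$. We have $|\psi(y)|\leq C\jy\|\psi\|_\cH$.

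By a \emph{cutoff} we mean a smooth real function $\zeta$ which is constant near $-\infty$ and zero near $+\infty$. Truncation and smoothing show that the functions $\phi\zeta$ span a dense subspace of both $\cH$ and $\cH\cap\mathcal L$. The expression
\begin{equation}\label{form}
\fh(\psi)=\int_{-\infty}^Y\left(\phi^2|(\psi/\phi)'|^2-e^{2y}|\psi|^2\right)+\frac{\phi'(Y)}{\phi(Y)}|\psi(Y)|^2+\int_Y^\infty|\psi'|^2
\end{equation}
does not depend on $Y$, and it is a bounded Hermitian form on $\cH$. For a cutoff $\zeta$,
\begin{equation}\label{formtest}
\fh(\psi,\phi\zeta)=\int\phi^2(\psi/\phi)'\zeta'-(\psi,\phi\zeta).
\end{equation}
On $\cH\cap\mathcal L$ the form is closed and bounded below by $-1$. The associated self-adjoint operator $H$ on $\mathcal L$ is, in the variable $r=e^y$, the radial part of the planar point interaction with eigenvalue $-1$ (see \cite[Chapter I.5]{AGHH}). The eigenfunction is $\phi$.

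To diagonalize $H$ we use the measure
$$
d\rho(\lambda)=\delta_{-1}+\frac{\mathbf 1_{\lambda>0}\,d\lambda}{\pi^2+\log^2\lambda}.
$$
A direct computation and Cauchy's formula on $\C\setminus(-\infty,0]$ give, respectively,
\begin{equation}\label{stieltjes}
\int_0^\infty\frac{d\rho(\lambda)}\lambda=1,\qquad\int\frac{d\rho(\lambda)}{\lambda+\tau}=\frac1{\log\tau}\quad(\tau>0,\ \tau\neq1).
\end{equation}
In particular, $L^2(|\lambda|d\rho)\subset L^1(d\rho)$.

\begin{lemma}\label{spectral}
There is a bounded injective linear map $\psi\mapsto\tilde\psi$ from $\cH$ to $L^2(|\lambda|d\rho)$ such that
\begin{equation}\label{diag}
\fh(\psi)=\int\lambda|\tilde\psi|^2\,d\rho,\qquad\mathsf q(\psi)=\int\tilde\psi\,d\rho .
\end{equation}
Suppose that $\psi:\R\to\cH$ is weakly continuous, that $F\in C(\R)$, and that
\begin{equation}\label{weak}
i\frac d{dt}(\psi,\phi\zeta)=\fh(\psi,\phi\zeta)-F(t)\,\zeta(-\infty)\qquad\text{for every cutoff }\zeta .
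\end{equation}
Then $g(t)=\widetilde{\psi(t)}$ satisfies, for all $t$ and $t_0$,
\begin{equation}\label{duhamel}
g(t,\lambda)=e^{-i\lambda(t-t_0)}g(t_0,\lambda)+i\int_{t_0}^te^{-i\lambda(t-t')}F(t')\,dt' .
\end{equation}
\end{lemma}

\begin{proof}
For $\tau>1$ let $G_\tau(y)=\phi(y+\frac12\log\tau)/\log\tau$. Then $G_\tau''=\tau e^{2y}G_\tau$, and $G_\tau'\phi-G_\tau\phi'\to-1$ as $y\to-\infty$. Integrating by parts in \eqref{formtest} and using density, we get
$$
\fh(\psi,G_\tau)+\tau(\psi,G_\tau)=\mathsf q(\psi),\qquad\mathsf q(G_\tau)=\frac1{\log\tau}.
$$
Thus $G_\tau$ is the image of the functional $\mathsf q$ under $(H+\tau)^{-1}$. By \eqref{stieltjes}, the spectral measure of this functional is $\rho$.

The functions $G_\tau$ span a dense subspace of $\mathcal L$. Indeed, if a radial $v\in L^2(\R^2)$ is orthogonal to every $K_0(\sqrt\tau\,r)$, then $\int_0^\infty\hat v(k)(k^2+\tau)^{-1}k\,dk=0$ for all $\tau>1$, and so $v=0$. The spectral theorem now gives a unitary map $\psi\mapsto\tilde\psi$ from $\mathcal L$ to $L^2(d\rho)$ for which \eqref{diag} holds on $\cH\cap\mathcal L$, and
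\begin{equation}\label{pairing}
(\psi,G_\tau)=\int\frac{\tilde\psi(\lambda)}{\lambda+\tau}\,d\rho,\qquad\tilde\psi(-1)=(\psi,\phi).
\end{equation}
We have $\int|\lambda||\tilde\psi|^2d\rho=\fh(\psi)+2|(\psi,\phi)|^2\leq C\|\psi\|_\cH^2$. So the map and the identities \eqref{diag} and \eqref{pairing} extend to $\cH$. If $\tilde\psi=0$, then $\fh(\psi,\cdot)=0$. Hence $\psi''=0$, and $\psi$ is constant because $\psi'\in L^2(0,\infty)$. As $(\psi,\phi)=0$, we get $\psi=0$.

By approximation, \eqref{weak} holds with $G_\tau$ in place of $\phi\zeta$ and $\mathsf q(G_\tau)$ in place of $\zeta(-\infty)$. Therefore
$$
\int\frac1{\lambda+\tau}\Big[i\big(g(t)-g(t_0)\big)-\int_{t_0}^t\big(\lambda g(t')-F(t')\big)dt'\Big]d\rho(\lambda)=0\qquad\text{for all }\tau>1 .
$$
By uniqueness for the Stieltjes transform, the bracket vanishes $\rho$-almost everywhere. This gives \eqref{duhamel}.
\end{proof}

\subsection{A Liouville theorem}

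The limit nonlinearity and its potential energy are the continuous functions
$$
f(q)=\beta^{-1}q\log|q|^2,\qquad\Phi(q)=\beta^{-1}|q|^2\left(\log|q|^2-1\right).
$$

\begin{thm}\label{liouville}
Let $0<\beta<1$. Let $g:\R\to L^2(|\lambda|d\rho)$ be bounded, and let $q(t)=\int g(t)\,d\rho$ be continuous. Suppose that \eqref{duhamel} holds with $F=f(q)$, and that
\begin{equation}\label{Eneg}
\int\lambda|g(t,\lambda)|^2\,d\rho\leq\Phi(q(t))\qquad\text{for all }t\in\R .
\end{equation}
Then $q\equiv0$.
\end{thm}

\begin{proof}
Put $g_0(t)=g(t,-1)$, so that $F=-ig_0'-g_0$. In the integral that defines $q$, the part $\lambda>L$ is small for large $L$, uniformly in $t$. The part $\lambda\leq L$ is Lipschitz in $t$ by \eqref{duhamel}. Hence $q$ and $F$ are uniformly continuous.

Choose sequences $t_0\to\pm\infty$ along which $e^{i\lambda t_0}g(t_0)$ has weak limits $g_\pm$. For $\chi\in C_c^\infty(0,\infty)$, formula \eqref{duhamel} gives
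\begin{equation}\label{rad}
\int g(t,\lambda)\chi(\lambda)\,d\lambda=\int e^{-i\lambda t}g_\pm(\lambda)\chi(\lambda)\,d\lambda+i\int_{\pm\infty}^tF(t')\hat\chi(t-t')\,dt' .
\end{equation}
We say that $g$ is \emph{nonradiating} if \eqref{rad} holds for both signs with $g_\pm=0$. In Steps 1--5 we assume that $g$ is nonradiating and $q\not\equiv0$, and we reach a contradiction.

\textbf{Step 1: holomorphic extension.} Subtracting the two identities \eqref{rad}, we get $F*\hat\chi=0$ for every $\chi$. So $\spec F\subset[0,\infty)$ and $F\in H^\infty(\C_+)$. In the identity with the plus sign we may rotate the contour to $t'=t+i\eta$. This gives
\begin{equation}\label{laplace}
g(t,\lambda)=\int_0^\infty e^{-\lambda\eta}F(t+i\eta)\,d\eta,\qquad\lambda>0 .
\end{equation}
Since $\hat F=(\tau-1)\hat g_0$, we also have $\spec g_0\subset[0,\infty)$.

The function $k=F+2g_0=g_0-ig_0'$ is bounded and uniformly continuous, and $g_0(t)=\int_0^\infty e^{-\eta}k(t+i\eta)\,d\eta$. By (H2), \eqref{laplace} and \eqref{stieltjes}, the four functions $g_0$, $F$, $g(\cdot,\lambda)$ and $q$ are convolutions of $k$ with finite measures. On $[0,\infty)$, the Fourier transforms of these measures are $(1+\tau)^{-1}$ times
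\begin{equation}\label{symbols}
1,\qquad\tau-1,\qquad\frac{\tau-1}{\lambda+\tau},\qquad\Theta(\tau)=\frac{\tau-1}{\log\tau},
\end{equation}
respectively, where $\Theta(0)=0$ and $\Theta(1)=1$. In particular, $q\in H^\infty(\C_+)$ and
\begin{equation}\label{logD}
\hat F=(\log\tau)\,\hat q\qquad\text{on }(0,\infty).
\end{equation}

\textbf{Step 2: $q$ has no real zeros.} Suppose that $q(t_0)=0$. By \eqref{Eneg},
$$
\int_0^\infty\lambda|g(t_0,\lambda)|^2\,d\rho\leq|g_0(t_0)|^2=\Big|\int_0^\infty g(t_0,\lambda)\,d\rho\Big|^2 .
$$
In view of \eqref{stieltjes}, equality holds in the Cauchy--Schwarz inequality. So $\lambda g(t_0,\lambda)$ is constant for $\lambda>0$. By \eqref{laplace}, $F$ is constant on the vertical ray above $t_0$, and hence $F\equiv F(t_0)=0$. Then $|q|$ takes only the values $0$ and $1$ on $\R$. By continuity $q\equiv0$, which we have excluded.

\textbf{Step 3: $q$ vanishes in the mean.} Choose $T_n\to\infty$ such that the averages of $k(\cdot+t')\overline k$ over $[-T_n,T_n]$ converge for every $t'$. We denote limits of such averages by $\langle\!\langle\,\cdot\,\rangle\!\rangle$. By Bochner's theorem there is a finite positive measure $m$ such that
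$$
\langle\!\langle(\alpha_1*k)\,\overline{\alpha_2*k}\rangle\!\rangle=\int\hat\alpha_1\overline{\hat\alpha_2}\,dm
$$
for all finite measures $\alpha_1,\alpha_2$. This identity shows that $m$ is supported in $[0,\infty)$. Let $dm_1=(1+\tau)^{-2}dm$. By \eqref{symbols},
$$
\langle\!\langle|q|^2\rangle\!\rangle=\int\Theta^2\,dm_1,\qquad\langle\!\langle F\overline q\rangle\!\rangle=\int(\tau-1)\Theta\,dm_1 .
$$
Multiplying the second identity in \eqref{stieltjes} by $\tau$ and differentiating, we find
$$
-1+(\tau-1)^2\int_0^\infty\frac{\lambda\,d\rho}{(\lambda+\tau)^2}=(\tau-1)\Theta-\Theta^2 .
$$
This also holds at $\tau=0$ and $\tau=1$. Now average \eqref{Eneg}, whose right side is $F\overline q-\beta^{-1}|q|^2$. Fatou's lemma on $\lambda>0$ and \eqref{symbols} give
$$
\langle\!\langle F\overline q\rangle\!\rangle-\langle\!\langle|q|^2\rangle\!\rangle\leq\langle\!\langle F\overline q\rangle\!\rangle-\beta^{-1}\langle\!\langle|q|^2\rangle\!\rangle .
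$$
Since $\beta<1$, we conclude that $\langle\!\langle|q|^2\rangle\!\rangle=0$. Hence also $\langle\!\langle|F|\rangle\!\rangle=0$.

\textbf{Step 4: the quotient $R=F/q$ has no poles.} The function $R$ is meromorphic in $\C_+$. By Step 2 it is continuous up to $\R$, where it equals the real function $\beta^{-1}\log|q|^2$. By reflection, it extends to a meromorphic function on $\C$ with $R(\overline z)=\overline{R(z)}$.

Let $\mathcal Z\subset\C_-$ be the set of conjugates of the zeros of $q$. It has no accumulation point in $\C$, and it contains the poles of $R$ in $\C_-$. Since $|q|^2=e^{\beta R}$ on $\R$, the formula
\begin{equation}\label{reflect}
q(z)=e^{\beta R(z)}\big/\,\overline{q(\overline z)},\qquad z\in\C_-\setminus\mathcal Z,
\end{equation}
extends $q$ holomorphically to $\C\setminus\mathcal Z$. We extend $F$ as $Rq$.

With $\gamma_E$ denoting Euler's constant, we claim that
\begin{equation}\label{logformula}
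F'(z)=i\int_0^\infty(\log\eta+\gamma_E)\,q''(z+i\eta)\,d\eta
\end{equation}
for $z\in\C_+$. On the line $\im z=\eta_0$, the right side is the convolution of $q$ with an integrable kernel. The Fourier transform of this kernel is $i\tau(\log\tau)e^{-\eta_0\tau}$ for $\tau>0$. By \eqref{logD} and (H1), the difference of the two sides is constant on this line, and so in $\C_+$. Both sides tend to $0$ as $\im z\to\infty$, by the Cauchy estimates. This proves the claim. By analytic continuation, \eqref{logformula} holds at every $z$ such that the ray $z+i[0,\infty)$ avoids $\mathcal Z$.

Suppose that $R$ has a pole. By symmetry it has one at some $z_0\in\C_-$, say $R(z)\sim\kappa(z-z_0)^{-n}$ with $n\geq1$ and $\kappa\neq0$. Choose a nonvertical direction $e^{i\vartheta}$ with $\re(\kappa e^{-in\vartheta})>0$, and put $z_r=z_0+re^{i\vartheta}$ and $v(r)=|q(z_r)|$. By \eqref{reflect}, $q'/q-\beta R'$ has at most a simple pole at $z_0$. Thus, for some small $r_1$ and all $0<r\leq r_1$,
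\begin{equation}\label{growth}
-v'(r)\geq c\,r^{-n-1}v(r),\qquad|q''(z_r)|\leq Cr^{-2n-2}v(r),\qquad|F'(z_r)|\geq c\,r^{-2n-1}v(r).
\end{equation}
For the last bound we used $F'=(R'+Rq'/q)\,q$. In particular, $v$ is decreasing and $v(r)\to\infty$ as $r\to0$.

If $r_1$ is small, the vertical rays above the points $z_r$ all avoid $\mathcal Z$. The right side of \eqref{logformula} is the integral of $[\log(-i(z'-z))+\gamma_E]\,q''(z')\,dz'$ along the ray above $z$. For $z=z_r$ we deform this ray into the segment $[z_r,z_{r_1}]$ followed by the ray above $z_{r_1}$. The latter contributes $O(1)$, so
$$
|F'(z_r)|\leq C+C\int_r^{r_1}\big(1+|\log(r'-r)|\big)\,(r')^{-2n-2}v(r')\,dr' .
$$
Where $r'-r\leq r^{n+1}$, we use $(r')^{-2n-2}v(r')\leq r^{-2n-2}v(r)$. Elsewhere we use $|\log(r'-r)|\leq C|\log r|$ and $(r')^{-2n-2}v(r')\leq-Cr^{-n-1}v'(r')$. The result is
$$
|F'(z_r)|\leq C\,|\log r|\,r^{-n-1}v(r).
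$$
This contradicts \eqref{growth} as $r\to0$.

\textbf{Step 5: $R$ is constant.} Factor $q=e^{i\alpha z}\mathsf B\mathsf O$ as in (H3). We claim that $e^{-i\alpha z}F\in H^\infty(\C_+)$. This is clear if $\alpha=0$. If $\alpha>0$, then $\spec q\subset[\alpha,\infty)$, and so $\spec F\subset\{0\}\cup[\alpha,\infty)$ by \eqref{logD}. Take a Schwartz function $\varphi$ such that $\hat\varphi$ is supported in $(-\alpha,\alpha)$ and equals $1$ near $0$. Then $\varphi*F$ is constant by (H1). The constant is zero because $\langle\!\langle|F|\rangle\!\rangle=0$. So $\spec F\subset[\alpha,\infty)$, as claimed.

By Step 4, $F$ vanishes at each zero of $\mathsf B$ to at least the same order. Hence $F=e^{i\alpha z}\mathsf BF_1$ with $F_1\in H^\infty(\C_+)$, and $R=F_1/\mathsf O$. The boundary values $\beta^{-1}\log|q|^2$ are real and belong to $L^1(\frac{dt}{1+t^2})$. By (H4), $R$ is constant. Then $|q|$ is a positive constant on $\R$, which contradicts Step 3.

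\textbf{Step 6: the general case.} We have shown that a nonradiating solution has $q\equiv0$. Then $F\equiv0$, so $g(\cdot,\lambda)=0$ for $\lambda>0$ by \eqref{rad}, and therefore $g_0\equiv0$.

Now let $g$ be arbitrary, and let $|t_n|\to\infty$. Along a subsequence, $q(t_n+\cdot)$ converges locally uniformly and $g(t_n+t)$ converges weakly for every $t$. The limit satisfies all the hypotheses of the theorem. It is nonradiating, because the first term on the right of \eqref{rad} tends to $0$ as $|t|\to\infty$. It follows that $q(t)\to0$ and $g_0(t)\to0$ as $|t|\to\infty$. By \eqref{Eneg}, $g(t)\to0$ in $L^2(|\lambda|d\rho)$. Thus $g$ is itself nonradiating, and $q\equiv0$.
\end{proof}

\section{The a priori estimate}\label{sec5}

We now transfer the Liouville theorem to the INLS equation.

\begin{prop}\label{rigidity}
Let $\sigma_n\to0$, $L_n\to\infty$ and $B_n\geq1$, with $\sigma_n^{1/3}\log B_n\to0$. Let $u_n\in C([-L_n,L_n];H^1)$ solve the INLS equation with $\sigma=\sigma_n$ and $b$ given by \eqref{bsigma}. Suppose that $\limsup_n\cE[u_n]\leq0$, and that $\cG[u_n(t)]\leq2$ and \eqref{mor} with $B=B_n$ hold for $|t|\leq L_n$. Then $\cG[u_n(0)]\to0$.
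\end{prop}

\begin{proof}
It suffices to prove this along a subsequence. The functions $W_n(t)$ associated to $u_n(t)$ satisfy \eqref{class}. We use the notation of Subsection \ref{sec32}, with $Y=Y_0$ unless stated otherwise, and we often omit the index $n$.

\textbf{Step 1: reduction to one scalar.} By \eqref{elow}, \eqref{Ibound} and \eqref{poinc}, for large $n$ we have
$$
D_-+D_+\leq C\left(1+|W^0(Y_0)|^2\right).
$$
Fix a nonzero smooth $\zeta_0\geq0$ supported in $[Y_0,Y_0+\delta_2]$, and let
$$
\ell(t)=\int e^{2y}w\zeta_0\,W^0(t)\,dy\Big/\int e^{2y}w\zeta_0\,dy .
$$
Then $|W^0(Y_0)-\ell|^2\leq\delta_2D_+$. If $\delta_2$ is small enough, it follows that
\begin{equation}\label{coercive}
D_-+D_++|q|^2+|W^0(Y_0)|^2\leq C\left(1+|\ell|^2\right).
\end{equation}
By Lemma \ref{inner}, $|W^0(y)|\leq C\jy(1+|\ell|)$. Likewise, the $H^1$ norm of $W^0$ on each fixed bounded interval is $O(1+|\ell|)$.

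For a cutoff $\zeta$, test \eqref{cyl} against $w\zeta$ and use \eqref{ode}. We obtain
\begin{equation}\label{weakn}
i\frac d{dt}\int e^{2y}w\zeta\,W^0\,dy=\int w^2\,\partial_yZ^0\,\zeta'\,dy-\int e^{2y}w\zeta\,W^0\,dy-\mathcal N_\zeta,
\end{equation}
where
$$
\mathcal N_\zeta=\frac{1+\sigma}\beta\int\frac{|Z|^{2\sigma}-1}\sigma\,Z\,\zeta\,d\mu .
$$
The last integrand is bounded by $C\|\zeta\|_{L^\infty}(1+|Z|^{3/2})$. So $|\mathcal N_\zeta|\leq C\|\zeta\|_{L^\infty}$ by \eqref{easy}, and the right side of \eqref{weakn} is at most $C_\zeta(1+|\ell|)$ in modulus. In particular,
\begin{equation}\label{gronwall}
|\ell'|\leq C(1+|\ell|).
\end{equation}

\textbf{Step 2: compactness.} Let $|t_n|\leq L_n/2$, and let $\Lambda_n\geq1$ satisfy $|\ell_n(t_n)|\leq C\Lambda_n$. Put $\psi_n(t)=\Lambda_n^{-1}W_n^0(t_n+t)$. By \eqref{gronwall}, $\ell_n(t_n+t)/\Lambda_n$ is bounded on bounded time intervals. By Step 1, $\psi_n(t)$ is bounded in $H^1_{loc}$, locally uniformly in $t$. By \eqref{weakn}, it is equicontinuous in $t$ in the sense of distributions. So a subsequence converges locally uniformly on $\R^2$ to a function $\psi$. By \eqref{coercive}, $\psi$ is locally bounded, hence weakly continuous, with values in $\cH$.

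For $y_1\leq y\leq Y_0$, Lemmas \ref{GS} and \ref{inner} give $|Z^0(y)-q|^2\leq CD_-/\jy$. Letting first $n\to\infty$ and then $y\to-\infty$, we find
\begin{equation}\label{qconv}
\Lambda_n^{-1}q_n(t_n+t)\to\mathsf q(\psi(t))\qquad\text{locally uniformly in }t .
\end{equation}
After division by $\Lambda_n$ and integration in time, the linear terms of \eqref{weakn} converge to those of \eqref{weak}. This follows from \eqref{formtest}, the convergence $w\to\phi$ and the bounds of Step 1.

\textbf{Step 3: $\ell_n$ is bounded on $[-L_n/2,L_n/2]$.} Otherwise, along a subsequence, we can apply Step 2 with $\Lambda_n=|\ell_n(t_n)|\to\infty$. Then $\psi(0)\neq0$. Since $\mathcal N_\zeta$ is bounded, $\psi$ solves \eqref{weak} with $F=0$. By \eqref{poinc}, \eqref{coercive} and \eqref{qconv}, we have $\mathsf q(\psi(t))=0$ for all $t$. Lemma \ref{spectral} gives
$$
\int e^{-i\lambda t}\,\widetilde{\psi(0)}(\lambda)\,d\rho(\lambda)=0\qquad\text{for all }t\in\R .
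$$
Hence $\widetilde{\psi(0)}=0$ and $\psi(0)=0$, a contradiction.

\textbf{Step 4: the limit solution.} Apply Step 2 with $t_n=0$ and $\Lambda_n=1$. By Step 3, the left side of \eqref{coercive} is bounded uniformly for $|t|\leq L_n/2$. So $\psi$ is bounded in $\cH$ on all of $\R$. The function $q_\infty(t)=\mathsf q(\psi(t))$ is continuous by \eqref{qconv}.

Fix $t$. By \eqref{easy}, \eqref{poinc} and \eqref{qconv}, both $Z_n-q_\infty$ and $\zeta-\zeta(-\infty)$ tend to $0$ in $\mu_n$-measure. The integrand of $\mathcal N_\zeta$ is bounded in $L^{4/3}(\mu_n)$, hence uniformly integrable. Moreover, $\sigma^{-1}(r^{2\sigma}-1)r\to r\log r^2$ and $\sigma^{-1}\Psi(r)\to r^2(\log r^2-1)$, uniformly for $r$ in bounded subsets of $[0,\infty)$. Therefore
$$
\mathcal N_\zeta\to f(q_\infty)\,\zeta(-\infty),\qquad I\to\Phi(q_\infty),
$$
where the second limit holds for every fixed $Y\leq Y_0$. The first limit shows that $\psi$ solves \eqref{weak} with $F=f(q_\infty)$. The second, together with \eqref{elow} and weak lower semicontinuity, gives
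$$
\int_Y^\infty|\psi'|^2\,dy+\frac{\phi'(Y)}{\phi(Y)}|\psi(Y)|^2\leq\Phi(q_\infty)+Ce^Y|q_\infty|^2 .
$$
Letting $Y\to-\infty$ and using \eqref{form}, we get $\fh(\psi(t))\leq\Phi(q_\infty(t))$.

By Lemma \ref{spectral}, the function $g=\tilde\psi$ satisfies the hypotheses of Theorem \ref{liouville}. Thus $q_n(0)\to0$. Finally, \eqref{Gcyl}, \eqref{hardy} and \eqref{outL2} give
$$
\cG[u_n(0)]\leq C\sigma\left(|q|^2\|w\|_{H^1}^2+\|X\|_{H^1(y<Y_0)}^2+\|W\|_{H^1(y>Y_0)}^2\right)\leq C|q_n(0)|^2+o(1),
$$
and the right side tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem is false. Then for every $n$ it fails with $\sigma_0=c_0=1/n$ and $C_0=n$. We obtain $\sigma_n\leq1/n$ and solutions $u_n$, with maximal times $T_n^*$, such that $\cS[u_n(0)]<\exp(\sigma_n^{-1/3}/n)$ and \eqref{universal} fails with the constant $n$. For $0<T<T_n^*$, set
$$
m_n(T)=\max_{0<t<T}\frac{\cG[u_n(t)]}{\cE_+[u_n]+t^{-\beta}+(T-t)^{-\beta}} .
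$$
This function is continuous, it tends to $0$ as $T\to0$, and it exceeds $n$ for some $T<T_n^*$. Choose $T_n$ with $m_n(T_n)=n$, and let $t_n$ be a time at which the maximum is attained. By Lemma \ref{morrey}, the bound \eqref{mor} holds on $[0,T_n]$ with
$$
B_n^2=C\sigma_n^{-1/\beta}\Big(n+\exp\frac{\sigma_n^{-1/3}}{n\beta}\Big).
$$
Since $n\leq1/\sigma_n$, we have $\sigma_n^{1/3}\log B_n\to0$.

Define $\lambda_n$ by $\lambda_n^{2\beta}\cG[u_n(t_n)]=1$, and let
$$
v_n(x,t)=\lambda_n^{\nu+\beta}u_n(\lambda_nx,\,t_n+\lambda_n^2t).
$$
This is the scaling \eqref{scaling}. It multiplies $\cG$ and $\cE$ by $\lambda_n^{2\beta}$, and it preserves \eqref{mor}. By the choice of $t_n$,
$$
\cE[v_n]\leq\frac1n,\qquad\min\{t_n,T_n-t_n\}\geq n^{1/\beta}\lambda_n^2\geq n\lambda_n^2 .
$$
For $|t|\leq n/2$, the distances from $t_n+\lambda_n^2t$ to $0$ and to $T_n$ are thus at least half of the corresponding distances from $t_n$. Hence $\cG[v_n(t)]\leq2$ for these times. Proposition \ref{rigidity} gives $\cG[v_n(0)]\to0$, whereas $\cG[v_n(0)]=1$. This contradiction proves the theorem.
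\end{proof}

\section{Blow-up rate and critical norm concentration}\label{sec6}

In this section $\sigma$ is fixed, and constants may depend on $\sigma$ and on the solution. For $\kappa\in2^{\mathbb Z}$, let $\Pi_\kappa$ be the Fourier projection onto $\kappa/2<|\xi|\leq\kappa$. The norm of $\dot B^{s_c}_{2,r}$ is the $\ell^r$ norm of the sequence $\kappa^{s_c}\|\Pi_\kappa f\|_{L^2}$.

\begin{proof}[Proof of Theorem \ref{critical}(i)]
Theorem \ref{main}, continuity at $t=0$ and conservation of energy give
\begin{equation}\label{typeI}
\|\nabla u(t)\|_{L^2}^2+P[u(t)]\leq C(T^*-t)^{-\beta},\qquad0\leq t<T^* .
\end{equation}
We use the Gagliardo--Nirenberg inequality (see \cite{Farah})
\begin{equation}\label{GN}
P[\varphi]\leq C\|\nabla\varphi\|_{L^2}^{2+2\sigma s_c}\|\varphi\|_{L^2}^{2\sigma\beta}.
\end{equation}
If $\|\varphi\|_{L^2}=1$ and $\hat\varphi$ is supported in $|\xi|\leq\kappa$, then H\"older's inequality gives
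\begin{equation}\label{force}
\int|x|^{-b}|u(t)|^{2\sigma+1}|\varphi|\,dx\leq P[u(t)]^{\frac{2\sigma+1}{2\sigma+2}}P[\varphi]^{\frac1{2\sigma+2}}\leq C\kappa^{\frac{1+\sigma s_c}{1+\sigma}}(T^*-t)^{-\beta\frac{2\sigma+1}{2\sigma+2}} .
\end{equation}
The integral of the right side over $[T^*-\kappa^{-2},T^*]$ equals $C\kappa^{-s_c}$.

We claim that $\|\Pi_\kappa u(t)\|_{L^2}\leq C\kappa^{-s_c}$ for all $t$ and $\kappa$. If $\kappa^{-2}>T^*$, this follows from conservation of mass. Otherwise, for $t\leq T^*-\kappa^{-2}$ it follows from \eqref{typeI}. For later times we apply Duhamel's formula from the time $T^*-\kappa^{-2}$ and use \eqref{force}. This proves the bound in $\dot B^{s_c}_{2,\infty}$.

By \eqref{force} and Duhamel's formula, the part of $u(t)$ with frequencies $|\xi|\leq\kappa$ converges in $L^2$ as $t\to T^*$. For $0\leq s<s_c$, the remaining part is $O(\kappa^{s-s_c})$ in $H^s$, uniformly in $t$. So $u(t)$ converges in $H^s$. Finally,
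$$
\kappa^{s_c}\|\Pi_\kappa u(t)\|_{L^2}\leq C\min\left\{\kappa^{s_c},\,1,\,\big(\kappa\sqrt{T^*-t}\big)^{-\beta}\right\}.
$$
We sum in $\ell^2$ and in $\ell^{\sigma_c}$. Together with the Sobolev embedding $\dot B^{s_c}_{2,\sigma_c}\subset L^{\sigma_c}$, this gives the logarithmic bound.
\end{proof}

The remaining statements use a variant of the compact embedding in \cite{CFG}.

\begin{lemma}\label{compact}
Let $v_n\in H^1$ be bounded in $\dot H^1\cap\dot B^{s_c}_{2,\infty}$, and let $v_n\to v$ in the sense of distributions. Then $P[v_n]\to P[v]$.
\end{lemma}

\begin{proof}
The sequence is bounded in $\dot H^s$ for $s_c<s\leq1$, and hence in $L^r$ for $\sigma_c<r\leq\frac{2N}{N-2}$. The number $r_0=\frac{N(2\sigma+2)}{N-b}$ is the Sobolev exponent of $s=\frac{1+\sigma s_c}{1+\sigma}$, so it lies in the interior of this range. H\"older's inequality with $r$ slightly below $r_0$ shows that $\int_{|x|>R}|x|^{-b}|v_n-v|^{2\sigma+2}$ is small for large $R$, uniformly in $n$. On $|x|\leq R$ we use H\"older's inequality with $r$ slightly above $r_0$, and Rellich's theorem.
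\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Statement (ii) and the upper bound in (i) follow at once from \eqref{universal}. We prove the lower bound directly, so as to cover every $N\geq3$. Given $t_n\to T^*$, put
\begin{equation}\label{resc}
\lambda_n=\|\nabla u(t_n)\|_{L^2}^{-1/\beta},\qquad v_n(x,t)=\lambda_n^{\nu+\beta}u(\lambda_nx,\,t_n+\lambda_n^2t).
\end{equation}
Then $\|\nabla v_n(0)\|_{L^2}=1$ and $E[v_n]\to0$. By Theorem \ref{critical}(i), $v_n(t)$ is bounded in $\dot B^{s_c}_{2,\infty}$.

Suppose that $(T^*-t_n)/\lambda_n^2\to0$. The first time $\tau_n>0$ with $\|\nabla v_n(\tau_n)\|_{L^2}=2$ then tends to $0$. On $[0,\tau_n]$, the equation shows that $\partial_tv_n$ is bounded against each test function. So, along a subsequence, $v_n(0)$ and $v_n(\tau_n)$ have the same distributional limit. Lemma \ref{compact} gives $P[v_n(\tau_n)]-P[v_n(0)]\to0$. But conservation of energy says that this difference equals $3(\sigma+1)$. This contradiction proves (i).

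For (iii), the map $T^*$ is lower semicontinuous by the local theory. Suppose that $u_0^k\to u_0$ in $\cB$, that $T^*(u_0)<\infty$, and that $T^*(u_0^k)\geq T^*(u_0)+\eta$ for some $\eta>0$. Apply \eqref{universal} to the data $u_0^k$ and let $k\to\infty$. We get $\cG[u(t)]\leq C_0(\cE_+[u_0]+t^{-\beta}+\eta^{-\beta})$ for $0<t<T^*(u_0)$, which contradicts blow-up. Hence $T^*$ is continuous. Finally, if $u_0\neq0$ and $E[u_0]\leq0$, then \eqref{GN} gives $\inf_t\|\nabla u(t)\|_{L^2}>0$. By (ii), such a solution is not global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}(ii)]
We follow the argument of \cite{CFG}, with Lemma \ref{compact} in place of the assumption on the $\dot H^{s_c}$ norm. Let $t_n\to T^*$, and define $v_n$ by \eqref{resc}. Along a subsequence, $v_n(0)\to v$ weakly in $\dot H^1$ and strongly in $L^{\sigma_c}_{loc}$. We have $\|\nabla v\|_{L^2}\leq1$. Since $E[v_n]\to0$, Lemma \ref{compact} gives $P[v]=\sigma+1$. By \eqref{GNcrit}, it follows that $\|v\|_{L^{\sigma_c}}\geq\|V\|_{L^{\sigma_c}}$, where the left side may be infinite.

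By Theorem \ref{dichotomy}(i), $\lambda_n\leq C\sqrt{T^*-t_n}$, and so $R(t_n)/\lambda_n\to\infty$. For every $L>0$ we therefore have, along the subsequence,
$$
\liminf_{n\to\infty}\int_{|x|\leq R(t_n)}|u(x,t_n)|^{\sigma_c}\,dx\geq\lim_{n\to\infty}\int_{|x|\leq L}|v_n(x,0)|^{\sigma_c}\,dx=\int_{|x|\leq L}|v|^{\sigma_c}\,dx .
$$
Let $L\to\infty$. Since the sequence $t_n$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
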